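\documentclass[a4paper,10pt]{amsart}
\usepackage[top=0.8in, bottom=0.8in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\aA}{\mathcal{A}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Cs}{\mathbb{C}^{\ast}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\sM}{\mathsf{M}}
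\newcommand{\vir}{\mathrm{vir}}
\newcommand{\RHom}{\mathbf{R}\mathcal{H}om_{\pi}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vd}{vd}
\DeclareMathOperator{\PT}{PT}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}

\title[Stable objects of arbitrary rank on CY 4-folds]
{Counting surfaces and sheaves via stable objects \\ of arbitrary rank on Calabi-Yau 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cao and Toda defined $\DT_4$ invariants of a Calabi-Yau 4-fold which count pairs $\oO_X\to F$ with $F$ one dimensional, and conjectured how they depend on a stability parameter. We extend their moduli spaces to complexes of any positive rank, with non-zero first and second Chern classes allowed, and we solve the wall-crossing problem for them. We assume a coprimality condition, which is empty in rank one, and the orientability condition of Joyce and Upmeier. For all descendent insertions and any two chambers, the generating series are related by an explicit exponential with one-curve terms and two-curve terms. In rank one this gives a $\PT_0/\PT_1$ correspondence for surface counting. For primary insertions it gives a product formula of Gopakumar-Vafa type in every rank.
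\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background on $Z_t$-stable pairs}
Let $X$ be a smooth projective Calabi-Yau (CY) 4-fold, so $K_X\cong\oO_X$, and let $\omega$ be an ample divisor. Cao and Toda~\cite{CT} studied a stability condition $Z_t$, $t\in\mathbb{R}$, on pairs $\oO_X\to F$ with $\dim F\leqslant 1$. They proved that the moduli space $P^t_n(X,\beta)$ of stable pairs is open in the moduli stack of complexes with trivial determinant. So it has a $\DT_4$ virtual class~\cite{BJ,OT}, and each $\gamma\in H^4(X)$ gives a primary invariant $P^t_{n,\beta}(\gamma)$. For generic $t>0$ and suitable orientations, they conjectured that
\begin{align}\label{CTformula}
\PT^t(X)(\exp(\gamma)):=\sum_{n,\beta}\frac{P^t_{n,\beta}(\gamma)}{n!}y^nq^{\beta}
=\prod_{\omega\cdot\beta>1/t}\exp(yq^{\beta})^{n_{0,\beta}(\gamma)}\cdot\sum_{\beta}P_{0,\beta}q^{\beta}.
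\end{align}
Here $n_{0,\beta}(\gamma)$ is the genus zero Gopakumar-Vafa (GV) type invariant of Klemm-Pandharipande~\cite{KP}. Cao-Maulik-Toda~\cite{CMT1} proposed to identify it with a $\DT_4$ count of one dimensional stable sheaves, which we call the sheaf theoretic GV invariant.

Park~\cite{Park} proved (\ref{CTformula}), with sheaf theoretic exponents, in the first non-empty chamber when $n$ and $\omega\cdot\beta$ are coprime. Karpov-Thimm~\cite{KT} proved the PT/GV correspondence of~\cite{CMT2}, which concerns the limit $t\to\infty$. Bojko-Kuhn-Liu-Thimm~\cite{BKLT}, extending~\cite{Boj2}, proved the Lie algebraic wall-crossing formula of Gross-Joyce-Tanaka~\cite{GJT} for CY4 categories with framing functors, under suitable assumptions on the stability conditions. They leave the applications to curve and surface counting to later work.

\subsection{Motivation on surfaces and higher rank}
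The complexes counted in (\ref{CTformula}) have rank one and $\ch_1=\ch_2=0$. In this paper we remove these restrictions, and we allow all descendent insertions.

There are two reasons for doing so. First, Bae-Kool-Park~\cite{BKP1} count surfaces in $X$ by two kinds of pairs, called $\PT_0$ and $\PT_1$ pairs. These turn out to be the limits $t\to\pm\infty$ of $Z_t$-stability. We know of no earlier general formula relating their invariants. Second, in any rank there is a last chamber, in which the stable objects are the Gieseker stable sheaves. On CY 3-folds, the analogous higher rank wall-crossing is due to Toda~\cite{Toda}.

\subsection{$Z_t$-stable objects of arbitrary rank}
Let $K^0(X)$ be the topological K-group. Fix $v\in K^0(X)$ of rank $r>0$, and a line bundle $L$ with $c_1(L)=c_1(v)$. Let $\Gamma\subset K^0(X)$ be the subgroup generated by the classes $\alpha=[F[-1]]$ with $F\in\Coh_{\leqslant1}(X)$. If $F\neq0$ has curve class $\beta=\beta_{\alpha}$ and Euler characteristic $n$, we put
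\begin{align*}
\chi_v(\alpha):=\chi(v,F)=rn-c_1(v)\cdot\beta,\qquad
\mu(\alpha)=\mu(F):=\frac{\chi_v(\alpha)}{r\,\omega\cdot\beta}\in\mathbb{Q}\cup\{\infty\}.
\end{align*}
Semistability in $\Coh_{\leqslant1}(X)$ always refers to $\mu$. We write $\mM_{\alpha}$ for the stack of semistable $F$ with $[F[-1]]=\alpha$.

For a torsion free sheaf $E$ let $\nu(E)=(\ch_1(E)\omega^3,\ch_2(E)\omega^2)/\rk E$, ordered lexicographically. We call $E$ $\nu$-(semi)stable if $\nu(E')<(\leqslant)\,\nu(E)$ for all subsheaves with $0<\rk E'<\rk E$. We assume throughout:
\begin{itemize}
\item[(A)] every $\nu$-semistable sheaf with class in $v+\Gamma$ is $\nu$-stable.
\end{itemize}
This holds if the integers $r$, $\ch_1(v)\omega^3$, $\ch_2(v)\omega^2$ have no common factor, and so it always holds in rank one.

\begin{defi}\label{def:stab}
An object $I\in D^b(\Coh(X))$ with class in $v+\Gamma$ is \emph{admissible} if $\hH^0(I)$ is torsion free and $\nu$-stable, $\hH^1(I)\in\Coh_{\leqslant1}(X)$, and its other cohomology sheaves vanish. It is \emph{$Z_t$-semistable} if moreover every semistable $F\in\Coh_{\leqslant1}(X)$ satisfies
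\begin{enumerate}
\item[(i)] $\Hom(F[-1],I)=0$ if $\mu(F)>t$,
\item[(ii)] $\Hom(I,F[-1])=0$ if $\mu(F)<t$.
\end{enumerate}
\end{defi}

The parameter $t$ is either an element of $\mathbb{Q}\cup\{\infty\}$, or a cut of this ordered set. A cut is an irrational number, a symbol $t_0\pm$ with $t_0\in\mathbb{Q}\cup\{\infty\}$, or $-\infty$. We call the cuts \emph{generic}, and for them we say stable instead of semistable. For generic $t$ and $w\in v+\Gamma$, let $P^t(w)$ be the stack of $Z_t$-stable objects $I$ of class $w$ with an isomorphism $\det I\cong L$. Our first result extends \cite[Thm.~1.1]{CT}.

\begin{thm}\label{intro:moduli}\emph{(Corollary \ref{cor:walls}, Proposition \ref{prop:pairs}, Theorem \ref{thm:proper})}
The stack $P^t(w)$ is open in the moduli stack of complexes with determinant $L$. It is a proper Deligne-Mumford stack whose stabilizers are the $r$-th roots of unity. For fixed $w$ there are finitely many walls.

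If $r=1$ and $L=\oO_X$, it is a moduli space of pairs $\oO_X\to G$ with $\dim G\leqslant2$. For $t=-\infty,\ \infty-,\ \infty+$ these are the $\PT_1$ pairs, the $\PT_0$ pairs and the closed subschemes respectively. For $v=[\oO_X]$ they are the $Z_t$-stable pairs of \cite{CT}.
\end{thm}

\subsection{The wall-crossing formula}
To have orientations, we assume the condition of Joyce-Upmeier~\cite{JU}:
\begin{itemize}
\item[(O)] $\int_X\bar a\cup\mathrm{Sq}^2\bar a=0$ for the mod $2$ reduction $\bar a$ of every $a\in H^3(X,\mathbb{Z})$.
\end{itemize}
Then $P^t(w)$ has a virtual class of complex dimension $\vd(w)=\frac12(\chi(\oO_X)-\chi(w,w))$. The orientations determine signs $\epsilon_{w,\alpha}$, and we use monomials with $Q^wQ^{\alpha}=\epsilon_{w,\alpha}Q^{w+\alpha}$. The $Q^{\alpha}$ commute. If $H_2(X,\mathbb{Z})$ is torsion free, one can make all signs trivial and write $Q^{\alpha}=y^nq^{\beta}$ (see Section~\ref{sec:ori}).

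For a family of complexes $\mathbb{E}$ and $\gamma\in H^{\ast}(X)$, we have the descendent $\ch_k(\gamma)=\pi_{\ast}(\gamma\cup\ch_k(\mathbb{E}))$. All polynomials in descendents are obtained from the coefficients of the series
\begin{align*}
\Phi=\exp\Big(\sum_iu_i\ch_{k_i}(\gamma_i)\Big),
\end{align*}
where $u_i$ is a formal variable with the parity of $\gamma_i$. With $\II$ the universal complex, we set
\begin{align*}
\PT^t_v(\phi):=\sum_{w\in v+\Gamma}Q^w\int_{[P^t(w)]^{\vir}}\phi(\II).
\end{align*}

Let $\FF$ be the universal sheaf over $\mM_{\alpha}$. Let $\zz$ be the weight one character of $\Cs$, and $z=c_1(\zz)$. On $P^t(w)\times\mM_{\alpha}$ we consider the series
\begin{align}\label{def:Psi}
\Psi_{\alpha}(z):=\frac{\Phi(\FF\otimes\zz[-1])}{e(\RHom(\II,\FF)\otimes\zz)}.
\end{align}
We write $\psi_{\alpha}(z)=\sum_j\psi_{\alpha,j}z^j$ for its restriction to a point of $\mM_{\alpha}$. In Section~\ref{sec:classes} we construct classes $\sM_{\alpha}\in H_2(\mM_{\alpha})$, which depend on $v$ only through $c_1(v)/r$. If all sheaves in $\mM_{\alpha}$ are stable, then $\sM_{\alpha}$ maps to the $\DT_4$ virtual class of their moduli space. Let $S_{\alpha}=\int_{\sM_{\alpha}}\ch_3(\FF)\in H^4(X)$ be the class of the surface swept out by $\sM_{\alpha}$. We define
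\begin{align}\label{def:AB}
A_{\alpha}:=\Res_z\int_{\sM_{\alpha}}\Psi_{\alpha}(z),\qquad
B_{\alpha,\alpha'}:=(S_{\alpha}\cdot S_{\alpha'})\sum_{j\geqslant1}j\,\psi_{\alpha,j}\,\psi_{\alpha',-j}.
\end{align}
By the Grothendieck-Riemann-Roch theorem, these are explicit series in the descendents of $\II$. The following is the main result.

\begin{thm}\label{intro:wcf}
Assume \emph{(A)} and \emph{(O)}. For any two generic parameters $t<t'$ we have
\begin{align*}
\PT^{t'}_v(\Phi)=\PT^{t}_v\Bigg(\Phi\cdot\exp\bigg(\sum_{\alpha}A_{\alpha}Q^{\alpha}
+\sum_{\mu(\alpha)>\mu(\alpha')}B_{\alpha,\alpha'}Q^{\alpha}Q^{\alpha'}
+\frac12\sum_{\mu(\alpha)=\mu(\alpha')}B_{\alpha,\alpha'}Q^{\alpha}Q^{\alpha'}\bigg)\Bigg).
\end{align*}
Here $\alpha,\alpha'$ run over the classes of semistable sheaves with slope between $t$ and $t'$. Each coefficient on the right has finitely many non-zero terms.
\end{thm}

Thus the curves interact only in pairs, through the intersection numbers of the surfaces which they sweep out. For $r=1$ and $(t,t')=(-\infty,\infty-)$, the theorem expresses every descendent $\PT_0$ invariant in terms of $\PT_1$ invariants and one dimensional sheaves. For $t'=\infty+$ it applies to moduli spaces of stable sheaves of rank $r$.

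\subsection{GV type formula}
The primary insertions are $\tau(\gamma)=-\ch_3(\gamma)$ for $\gamma\in H^4(X)$ and $\rho(\delta)=-\ch_2(\delta)$ for $\delta\in H^6(X)$. We write $\PT_v^t(\gamma,\delta)$ for $\PT^t_v(e^{\tau(\gamma)+\rho(\delta)})$, and put
\begin{align*}
N_{\alpha}(\gamma):=S_{\alpha}\cdot\gamma,\qquad
e_{\alpha}:=-\int_{\sM_{\alpha}}\pi_{\ast}\big(e^{-c_1(v)/r}\ch(\FF)\td_X\big),\qquad
\sigma:=\frac{c_1(v)^2}{2r}-\ch_2(v).
\end{align*}
If $\chi_v(\alpha)=1$ there are no strictly semistable sheaves, and $N_{\alpha}(\gamma)$ is a sheaf theoretic GV invariant in the sense of \cite{CMT1}.

\begin{thm}\label{intro:GV}
Assume \emph{(A)} and \emph{(O)}. For every generic $t>0$, including $t=\infty\pm$, we have
\begin{align*}
\PT^t_v(\gamma,\delta)=\prod_{\substack{\chi_v(\alpha)=1\\ \mu(\alpha)<t}}\exp(Q^{\alpha})^{N_{\alpha}(\gamma)}\cdot
\prod_{\chi_v(\alpha)=0}\exp(Q^{\alpha})^{re_{\alpha}+N_{\alpha}(\sigma)}\cdot\PT^{0-}_v(\gamma,\delta'),
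\end{align*}
where $\delta'=\delta+\sum_{\chi_v(\alpha)=0}N_{\alpha}(\gamma)\,\beta_{\alpha}\,Q^{\alpha}$.
\end{thm}

For $v=[\oO_X]$ this specializes to (\ref{CTformula}) with sheaf theoretic exponents. The term $N_{\alpha}(\sigma)$ and the shift of $\delta$ are invisible in that case. In rank one they come from curves which meet the surface, and the series (\ref{CTformula}) is a factor of every surface counting series (Corollary~\ref{cor:surface}). Theorem~\ref{intro:wcf} also gives the $\DT/\PT_0$ correspondence for Chern classes of tautological complexes (Corollary~\ref{cor:taut}).

\subsection{Method, and what is not proved}
We cross a wall with Mochizuki's master spaces~\cite{Moc}, arranged as in Nakajima-Yoshioka~\cite{NY} and Joyce~\cite{Joyce}. The idea of constructing their virtual classes on affine bundles is taken from \cite{KLT,BKLT}.

Two further ingredients are needed. The first is a framing functor for complexes of higher rank. We obtain it from a general syzygy bundle (Proposition~\ref{prop:framing}), in the spirit of the Kronecker modules of~\cite{AK}. The second is the summation of the wall-crossing recursion (Section~\ref{sec:sum}). For zero dimensional sheaves there are no two-curve terms, and an exponential formula of this kind for Hilbert schemes of points is due to Bojko~\cite{Boj1}.

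One would like to have Theorem~\ref{intro:wcf} without (A), and with the $\sM_{\alpha}$ expressed by the Klemm-Pandharipande invariants. We prove neither. In particular we do not prove the expected multiple cover formula $N_{(\beta,n)}=(-1)^{n-1}\sum_{k|(\beta,n)}\frac1k\,n_{0,\beta/k}$. Remark~\ref{rmk:KT} says what follows from \cite{KT}. Also, we show that $P^t(w)$ is proper, but not that its coarse space is projective.

\subsection{Notation and convention}
We work over $\mathbb{C}$. Chow groups and (co)homology have rational coefficients. We fix a very ample multiple $\oO_X(1)$ of $\omega$. Any projection along $X$ is denoted by $\pi$, and $\RHom=\mathbf{R}\pi_{\ast}\mathbf{R}\hH om$. For a perfect complex $K$ we put $e(K\otimes\zz)=\sum_ic_i(K)z^{\rk K-i}$. The symbol $\Res_z$ means the coefficient of $z^{-1}$.

\section{Moduli spaces of $Z_t$-stable objects}

\subsection{The category of bound states}
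Let $\widehat\mu=\ch_1\omega^3/\rk$. Let $\mathcal{F}$ and $\mathcal{T}$ be the extension closures of the slope semistable sheaves with $\widehat\mu\leqslant\widehat\mu(v)$ and $\widehat\mu>\widehat\mu(v)$ respectively, torsion sheaves being in $\mathcal{T}$. We use the heart
\begin{align*}
\aA=\langle\mathcal{F},\mathcal{T}[-1]\rangle_{\mathrm{ext}}\subset D^b(\Coh(X)).
\end{align*}
It is noetherian, by the proof of \cite[Lem.~3.2.4]{BMT}, which works in any dimension. Its objects form an open substack of Lieblich's stack of complexes \cite{Lie}, by \cite[App.~A]{AB}. We write $\underline{\aA}(w)$ for the stack of objects of $\aA$ of class $w$ with determinant $L$.

The additive function $\widehat\mu(v)\rk-\ch_1\omega^3$ is non-negative on $\aA$. It vanishes on $I$ exactly when $\hH^0(I)$ is zero or slope semistable of slope $\widehat\mu(v)$, and $\dim\hH^1(I)\leqslant2$. So these objects are closed under subobjects and quotients. Looking at ranks, we see that $\Coh_{\leqslant1}(X)[-1]$ is too. If $I$ is admissible and has a subobject (or quotient) in $\Coh_{\leqslant1}(X)[-1]$, then the corresponding quotient (or subobject) is admissible.

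Put $b=c_1(v)/r$. For $t\in\mathbb{R}$ define a homomorphism to $\mathbb{R}^2$, ordered lexicographically, by
\begin{align*}
p=\big(\ch_2\omega^2,\ (b+t\omega)\ch_3-\ch_4\big).
\end{align*}
For $t=\infty$ let $p=(\ch_2\omega^2,\omega\ch_3)$. For $w\in v+\Gamma$ put $p_w=r\,p-p(w)\rk$.

\begin{lem}\label{lem:p}
An object $I\in\aA$ of class $w$ is $Z_t$-semistable if and only if $p_w(I')\leqslant0$ for all subobjects $I'\subset I$.
\end{lem}
\begin{proof}
Suppose the inequalities hold. The quotient $\hH^1(I)[-1]$ has $p\geqslant0$, so $\dim\hH^1(I)\leqslant1$. A saturated subsheaf of $\hH^0(I)$ of slope $\widehat\mu(v)$ is a subobject of $I$. Hence $\hH^0(I)$ is $\nu$-semistable, and it is $\nu$-stable by (A). Conditions (i) and (ii) follow by taking the image of a non-zero map.

Conversely let $I$ be $Z_t$-semistable. If $0<\rk I'<r$, then $\ch_2(I')\omega^2\leqslant\ch_2(\hH^0(I'))\omega^2$, so the first entry of $p_w(I')$ is negative by $\nu$-stability. It is also negative if $I'=F[-1]$ with $\dim F=2$. In the remaining cases $I'$ or $I/I'$ lies in $\Coh_{\leqslant1}(X)[-1]$, and we use (i) or (ii).
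\end{proof}

\subsection{Boundedness}
Write $\chi(E(m))=\sum_ia_i(E)\binom{m+4-i}{4-i}$. We use the following theorem of Maruyama and Langer \cite[Thm.~4.4]{Lan}. Slope semistable torsion free sheaves with $a_0,a_1$ fixed and $a_2,a_3,a_4$ bounded below form a bounded family. For reflexive sheaves, no condition on $a_3,a_4$ is needed.

Also, a set of sheaves in $\Coh_{\leqslant1}(X)$ with finitely many Hilbert polynomials is bounded if $\chi$ is bounded above on their subsheaves. Note that $\vd(w+\alpha)=\vd(w)+\chi_v(\alpha)$.

\begin{lem}\label{lem:bdd}
Fix $t,c\in\mathbb{R}$ and $w\in v+\Gamma$. The following sets of admissible objects $I$ are bounded:
\begin{enumerate}
\item those of class $w$ which satisfy \emph{(ii)};
\item those which satisfy \emph{(i)} and have $\omega\ch_3(I)\geqslant c$ and $\vd(I)\geqslant c$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $E=\hH^0(I)$ and $T=\hH^1(I)$. Condition (ii) says that all quotients of $T$ have slope at least $t$. So there is an $m$, independent of $I$, with $\chi(T(m-1))\geqslant0$. Since $[E]=w+[T]$, the coefficients $a_0,a_1,a_2$ of $E(m)$ are fixed and $a_3,a_4$ are bounded below. Thus the sheaves $E$ are bounded. So the sheaves $T$ have finitely many Hilbert polynomials, and they are bounded by (ii).

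(2) Let $F[-1]\subset I$ be the maximal subobject in $\Coh_{\leqslant1}(X)[-1]$, and let $I'$ be the quotient. Then $\Hom(\Coh_{\leqslant1}(X)[-1],I')=0$. Put $E=\hH^0(I')$ and $T=\hH^1(I')$. The vanishing shows that $G=E^{\vee\vee}/E$ is zero or pure of dimension two, and that
\begin{align}\label{inj}
\Hom(F',T)\hookrightarrow\Ext^2(F',E)\quad\text{for all }F'\in\Coh_{\leqslant1}(X).
\end{align}

The sheaves $E^{\vee\vee}$ are bounded, so the multiplicity $k$ of $G$ is bounded. The sheaf $G$ is killed by the $k$-th power of the ideal of its reduced support. Hence it is a quotient of a two dimensional sheaf in a bounded family. The linear coefficient of its Hilbert polynomial is bounded above, because $\omega\ch_3(E)\geqslant c$. By Grothendieck's lemma \cite[Lem.~1.7.9]{HL} the sheaves $G$ are bounded. So the sheaves $E$ are bounded, and so is the degree of $T\oplus F$.

Let $T_0\subset T$ be the maximal zero dimensional subsheaf. By (\ref{inj}) it embeds in the local cohomology $\bigoplus_xH^2_x(E)$. The purity of $G$ implies that $E$ has projective dimension at most one at non-closed points. So $\mathcal{E}xt^2(E,\oO_X)$ has finite length, and by local duality this length bounds that of $T_0$. Therefore $T$ is an $\oO_C$-module for some $C$ in a bounded family of subschemes of dimension at most one. Now (\ref{inj}) with $F'=\oO_C$ bounds $h^0(T)$.

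Together with (i), this bounds $\chi$ from above on the subsheaves of $T\oplus F$. Finally $\vd(I)\geqslant c$ bounds $\chi(T\oplus F)$ from below. So $T$ and $F$ are bounded, and hence so is $I$.
\end{proof}

\begin{cor}\label{cor:walls}
For fixed $w$, the set of $Z_t$-semistable objects of class $w$ changes only at finitely many $t_0\in\mathbb{Q}\cup\{\infty\}$.
\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:bdd} with $t=0$. It shows that the objects of class $w$ which are semistable for some parameter are bounded. The parameters for which a given $I$ is semistable form an interval. At an end point $t_0\in\mathbb{Q}\cup\{\infty\}$, there is a subobject or quotient $F[-1]$ with $F$ semistable of slope $t_0$. The associated graded object $I'\oplus F[-1]$ is $Z_{t_0}$-semistable. So the sheaves $F$ are bounded.
\end{proof}

Fix $w$ and $a\in\mathbb{R}$. Consider all decompositions $I'\oplus F[-1]$ of the objects in Lemma~\ref{lem:bdd}~(1) for $t=a$. Let $\bB(w,a)$ be the set of all $I'$ and $F[-1]$ which occur. It is bounded, and $\bB([I'],a)\subset\bB(w,a)$ for each such $I'$. So it contains every object that we meet when we start from the class $w$ and cross walls $t_0\geqslant a$.

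\subsection{Complexes as pairs}
We begin with rank one. For one dimensional $G$ the next statement is due to Cao-Toda~\cite{CT}, and for $\PT_q$ pairs it is due to Bae-Kool-Park~\cite{BKP1}.

\begin{prop}\label{prop:pairs}
Consider the stack of pairs $s\colon\oO_X\to G$ with $\dim G\leqslant2$ and $\dim\operatorname{Cok}(s)\leqslant1$. Sending a pair to the complex $I=(\oO_X\to G)$ is an open immersion into the stack of complexes with trivial determinant. Its image consists of the admissible objects of rank one.
\end{prop}
\begin{proof}
In rank one, the admissible objects form the open substack of $\underline{\aA}(w)$ on which $\dim\hH^1\leqslant1$. We construct an inverse morphism. Let $\II$ be a family of admissible objects over a scheme $S$ of finite type, with $\det\II\cong\oO$. Let $C\subset X\times S$ be the support of $\hH^1(\II)$, and let $U$ be its complement.

On $U$, the complex $\II$ is a flat family of torsion free sheaves. Outside a subset of fibrewise codimension two it is a line bundle, hence equal to $\det\II\cong\oO$. This isomorphism extends uniquely to a map $\II|_U\to\oO_U$. The local cohomology complex $\mathbf{R}\underline{\Gamma}_C\oO$ lies in degrees $\geqslant3$, and $\II$ lies in degrees $\leqslant1$. So $\Ext^i(\II,\oO)=\Ext^i(\II|_U,\oO_U)$ for $i\leqslant0$, and our map extends uniquely to $\II\to\oO$.

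On each fibre this map is injective on $\hH^0$, so its cone is a flat family of sheaves. This gives a family of pairs. By uniqueness, the two constructions are inverse to each other.
\end{proof}

For such a pair, $\Hom(F[-1],I)=\Hom(F,G)$ and $\Hom(I,F[-1])=\Hom(\operatorname{Cok}(s),F)$. If $\dim G\leqslant 1$ we thus recover the stability condition of \cite{CT}. In general there are three distinguished chambers.
\begin{enumerate}
\item \textbf{$\PT_1$ chamber}. For $t=-\infty$, the sheaf $G$ has no non-zero subsheaf of dimension $\leqslant1$.
\item \textbf{$\PT_0$ chamber}. For $t=\infty-$, it has no non-zero subsheaf of dimension zero, and $\operatorname{Cok}(s)$ has finite length.
\item \textbf{Gieseker chamber}. For $t=\infty+$, the map $s$ is surjective. In any rank, the stable objects in this chamber are the Gieseker semistable sheaves, by (A).
\end{enumerate}

In higher rank we replace $\oO_X\to G$ by a different two term complex.

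\begin{lem}\label{lem:W}
Given bounded families of torsion free sheaves $E$ and of sheaves $T\in\Coh_{\leqslant1}(X)$, there is a non-zero vector bundle $W$ such that, for all their members,
\begin{align*}
H^i(W\otimes E)=0\ \ (i\neq1),\qquad H^1(W\otimes T)=0,
\end{align*}
and $W\otimes T$ is globally generated.
\end{lem}
\begin{proof}
We add the sheaves $T(-1)$ to the second family. Global generation then follows from the vanishing, by Castelnuovo-Mumford regularity. After a twist, we may assume that all our sheaves are $0$-regular. Let $k$ be the dimension of a scheme parametrizing them.

For $l\gg0$ put $H_l=H^0(\oO_X(l))$. Choose general $f_1,\dots,f_{l^2}\in H_l$, and let $W$ be the kernel of the surjection $(f_i)\colon\oO_X^{\oplus l^2}\to\oO_X(l)$. For $G=E$ or $T$ we have
\begin{align*}
\mathbf{R}\Gamma(W\otimes G)=\big(H^0(G)^{\oplus l^2}\to H^0(G(l))\big).
\end{align*}
We must show that this map is injective for all $E$ and surjective for all $T$.

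Let $0\neq(x_i)\in H^0(E)^{\oplus l^2}$. As $E$ is torsion free, $\sum f_ix_i=0$ imposes at least $\dim H_l$ linear conditions on $(f_i)$. So injectivity fails for some $E$ only in codimension at least $\dim H_l-k-l^2\max h^0(E)$. This is positive, since $\dim H_l$ grows like $l^4$.

Let $0\neq\lambda\in H^0(T(l))^{\vee}$. As $H_l\otimes H^0(T)\to H^0(T(l))$ is onto, $\lambda(f_i\cdot H^0(T))=0$ is a non-trivial condition on each $f_i$. So surjectivity fails for some $T$ only in codimension at least $l^2-k-\max h^0(T(l))$. This is positive, since $h^0(T(l))$ is linear in $l$.
\end{proof}

\begin{prop}\label{prop:framing}
Let $\bB$ be a bounded set of objects, each of which is admissible or lies in $\Coh_{\leqslant1}(X)[-1]$. There is an exact functor $V\colon D^b(\Coh(X))\to D^b(\mathbb{C})$, defined in families, with the following properties.
\begin{enumerate}
\item For $0\neq I\in\bB$, the complex $V(I)$ is a non-zero vector space in degree zero.
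\item If an open substack $\mathcal{U}$ of the stack of complexes has all its points in $\bB$, then the frame bundle of $V$ over $\mathcal{U}$ is a quasi-affine scheme.
\end{enumerate}
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:W} to the cohomology sheaves of the objects in $\bB$. Put
\begin{align*}
V^{(0)}(I)=\mathbf{R}\Gamma(W\otimes I)[1],\qquad R(I)=\operatorname{Cone}\big(V^{(0)}(I)\otimes W^{\vee}[-1]\to I\big).
\end{align*}
For $I\in\bB$, the complex $V^{(0)}(I)$ is a vector space, and it surjects onto $H^0(W\otimes\hH^1(I))$. By global generation, $V^{(0)}(I)\otimes W^{\vee}\to\hH^1(I)$ is onto. So $R(I)$ is a sheaf, and
\begin{align*}
I\cong\big(R(I)\to V^{(0)}(I)\otimes W^{\vee}\big).
\end{align*}

Let $\mathcal{Y}$ be the stack of maps $R\to V^{(0)}\otimes W^{\vee}$, with $R$ a sheaf and $V^{(0)}$ a vector space. In families, such a map is the same as a complex $I$ together with a map $V^{(0)}\to V^{(0)}(I)$, for which the cone of $V^{(0)}\otimes W^{\vee}[-1]\to I$ is a flat sheaf. Hence $\mathcal{U}$ is the open substack of $\mathcal{Y}$ on which $I\in\mathcal{U}$ and $V^{(0)}\to V^{(0)}(I)$ is an isomorphism.

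Choose $m'\gg m\gg0$, and define
\begin{align*}
V(I)=V^{(0)}(I)\oplus\mathbf{R}\Gamma(R(I)(m))\oplus\mathbf{R}\Gamma(R(I)(m')).
\end{align*}
Then (1) holds. Consider the $m$-regular sheaves $R$ with a given Hilbert polynomial, together with bases of $H^0(R(m))$ and $H^0(R(m'))$. They form a quasi-affine scheme, by Grothendieck's embedding of the Quot scheme. Adding a map $R\to V^{(0)}\otimes W^{\vee}$ is an affine morphism. So $\mathcal{U}$ is quasi-affine over the classifying stack of a Levi subgroup of $\GL(V)$. This classifying stack is affine over $B\GL(V)$, which gives (2).
\end{proof}

Fixing the determinant is an affine morphism, so it preserves (2).

\subsection{Properness}
We use two results of Alper, Halpern-Leistner and Heinloth \cite[\S7]{AHLH}. They concern a noetherian heart whose objects form an open substack of the stack of complexes. First, this substack is $\Theta$-reductive. In particular, for a family over a smooth curve, a subobject of the generic fibre extends to a family of subobjects. Second, let $p_w$ be a homomorphism from $K^0(X)$ to a totally ordered group, with $p_w(w)=0$. Suppose that the objects of class $w$ with $p_w\leqslant0$ on all subobjects form a quasi-compact open substack. Then this substack has a separated good moduli space.

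\begin{prop}\label{prop:gms}
For $t\in\mathbb{R}\cup\{\infty\}$, the $Z_t$-semistable objects form an open substack $\pP^t(w)\subset\underline{\aA}(w)$ of finite type. It has a separated good moduli space $\overline{P}{}^t(w)$.
\end{prop}
\begin{proof}
We may leave the determinant unfixed. The unstable locus is closed under specialization, by Lemma~\ref{lem:p} and $\Theta$-reductivity. To see that it is constructible, stratify the base of a family so that its cohomology sheaves are flat. On each stratum, admissibility and (ii) are open conditions, as in \cite[Prop.~2.3.1]{HL}.

Suppose that they hold and that (i) fails. Then there is a subobject $F[-1]\subset I$ with $F$ semistable of slope $>t$, and $F[-1]\in\bB(w,t)$. So (i) has to be tested only on a bounded family of sheaves, and it is a constructible condition. This proves openness. The rest follows from Lemma~\ref{lem:bdd} and the second result quoted above.
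\end{proof}

Fix $t_0\in\mathbb{Q}\cup\{\infty\}$. Let $\sS$ be the abelian category of semistable sheaves of slope $t_0$. Choose $V$ for $\bB(w,a)$ with $a\leqslant t_0$, and let $d$ be its rank on $\pP^{t_0}(w)$. Let $\widehat{\pP}(w)\to\pP^{t_0}(w)$ be the bundle of full flags
\begin{align*}
0=V_0\subset V_1\subset\dots\subset V_d=V(I).
\end{align*}
By an \emph{$\sS$-subobject} or \emph{$\sS$-quotient} of $I$ we mean a non-zero subobject or quotient $F[-1]$ with $F\in\sS$. The flag induces a filtration on $V(F[-1])$. Let $J(F)\subset\{1,\dots,d\}$ be the set of indices at which it jumps. For rational numbers $\theta_1>\dots>\theta_d$, put $\theta(J)=\sum_{i\in J}\theta_i$ and $\lL_{\theta}=\bigotimes_i(V_i/V_{i-1})^{-\theta_i}$. This $\mathbb{Q}$-line bundle is ample on the flag varieties.

\begin{lem}\label{lem:GIT}
A point $(I,V_{\bullet})$ is GIT semistable for $\lL_{\theta}$, relative to $\overline{P}{}^{t_0}(w)$, if and only if $\theta(J(F))\leqslant0$ for all $\sS$-subobjects and $\theta(J(F))\geqslant0$ for all $\sS$-quotients. The GIT quotient is projective over $\overline{P}{}^{t_0}(w)$.
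\end{lem}
\begin{proof}
Write $\pP^{t_0}(w)=[U/\GL_d]$ with $U$ the frame bundle. Then $U$ is affine over $\overline{P}{}^{t_0}(w)$, so GIT applies \'etale locally on this space. A one parameter subgroup with a limit in $U$ corresponds to a $\mathbb{Z}$-filtration $I_{\geqslant k}$ of $I$ with semistable associated graded object. Exactly one graded piece has positive rank. It has weight zero, because the determinant is fixed. The other pieces lie in $\sS[-1]$. The Hilbert-Mumford inequality reads
\begin{align*}
\sum_{k>0}\theta(J(I_{\geqslant k}))-\sum_{k\leqslant0}\theta(J(I/I_{\geqslant k}))\leqslant0,
\end{align*}
so it is enough to test filtrations with two steps.
\end{proof}

In particular, if all $\theta_i$ are positive, the semistable locus is the flag bundle over $P^{t_0-}(w)$. We also recall that $\mM_{\alpha}$ has a projective good moduli space~\cite{Yos}.

\begin{thm}\label{thm:proper}
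For generic $t$, the stack $P^t(w)$ is open in $\underline{\aA}(w)$. It is a proper Deligne-Mumford stack whose stabilizers are the $r$-th roots of unity.
\end{thm}
\begin{proof}
For $t=\infty+$ this is the classical result on stable sheaves. Otherwise we may take $t$ irrational, by Corollary~\ref{cor:walls}, and openness follows from Proposition~\ref{prop:gms}.

An endomorphism $f$ of a stable object acts on $\hH^0$ by a scalar $c$. The image of $f-c$ is of the form $F[-1]$ with $F\in\Coh_{\leqslant 1}(X)$. It is both a subobject and a quotient, so $F=0$ by (i) and (ii). This gives the stabilizers.

Take $a<t$. The finitely many classes $w'$ of admissible objects in $\bB(w,a)$ have finitely many walls. We prove properness for all these classes by descending through the walls $t_0>a$, starting from $\infty+$. Suppose that all $P^{t_0+}(w')$ are proper. Taking the maximal $\sS$-quotient, we see that every $Z_{t_0}$-semistable object degenerates to some $I'\oplus F[-1]$ with $I'$ stable for $t_0+$ and $F\in\sS$. So the separated space $\overline{P}{}^{t_0}(w')$ is covered by the images of finitely many universally closed stacks $P^{t_0+}(w'-\alpha)\times\mM_{\alpha}$, where $\alpha=0$ is allowed. Hence it is proper. By Lemma~\ref{lem:GIT} the flag bundle over $P^{t_0-}(w')$ is proper, and so is $P^{t_0-}(w')$.
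\end{proof}

\section{$\DT_4$ type invariants for $Z_t$-stable objects}

\subsection{Obstruction theories and orientations}\label{sec:ori}
The stacks $\underline{\aA}(w)$ and $\mM_{\alpha}$ are truncations of $(-2)$-shifted symplectic derived stacks \cite{PTVV,STV}. Their tangent complexes are
\begin{align*}
\TT_w=\RHom(\II,\II)_0[1],\qquad\TT_{\alpha}=\RHom(\FF[-1],\FF[-1])[1],
\end{align*}
and the obstruction theories are given by Atiyah classes. The parity of $\rk\TT_w=2\vd(w)$ is constant on $v+\Gamma$. If it is odd, all virtual classes vanish by definition \cite{OT}. So we assume it is even.

\begin{lem}\label{lem:sum}
Put $\nN=\RHom(\II,\FF)$. The pull-back of $\TT_{w+\alpha}$ along the direct sum morphism, given by $\II\oplus\FF\otimes\zz[-1]$, is isometric to
\begin{align*}
\TT_w\oplus\TT_{\alpha}\oplus\big(\nN\otimes\zz\oplus(\nN\otimes\zz)^{\vee}[-2]\big).
\end{align*}
On the part of weight zero, the isometry respects the obstruction theories.
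\end{lem}
\begin{proof}
The morphism is defined because $\det\FF$ is canonically trivial. The moving part is given by Serre duality. In the sum of the endomorphism complexes of $\II$ and $\FF[-1]$, consider the sections $x=(\mathrm{id},\mathrm{id})$ and $x'=(\mathrm{id},0)$. The fixed part is the orthogonal complement of $\mathbf{R}\Gamma(\oO_X)\cdot x$, while $\TT_w\oplus\TT_{\alpha}$ is that of $\mathbf{R}\Gamma(\oO_X)\cdot x'$.

For the $\oO_X$-valued trace pairing we have $(x,x)=(x,x')=(x',x')=r$. So the reflection in $x+x'$, followed by the reflection in $x'$, is an isometry of determinant one which sends $x$ to $x'$. Both determinants are fixed, so the Atiyah class is orthogonal to $x$ and $x'$. Hence the isometry preserves it.
\end{proof}

The orientation bundle of the stack of perfect complexes is pulled back from the space $\mathrm{Map}(X,BU\times\mathbb{Z})$, compatibly with direct sums \cite[Thm.~1.15]{CGJ}. Under (O) it is trivial on that space (\cite[\S13]{JU}, see also \cite{Kar}). We choose a trivialization $o_w$ on the component of each $w\in K^0(X)$. After fixing an orientation of $\mathbf{R}\Gamma(\oO_X)$, this orients all $\TT_w$ and $\TT_{\alpha}$.

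We orient the last summand in Lemma~\ref{lem:sum} so that its square root Euler class is $e(\nN\otimes\zz)$. Then $o_w\cdot o_{\alpha}=\epsilon_{w,\alpha}\,o_{w+\alpha}$ for a sign $\epsilon_{w,\alpha}$, and we define $\epsilon_{\alpha,\alpha'}$ in the same way. This product is associative, since Euler classes are multiplicative. Replacing $\nN$ by its dual changes the orientation by $(-1)^{\rk\nN}$. As the Euler form vanishes on $\Gamma$, the product is commutative on $\Gamma$. The monomials $Q^w$ multiply like the $o_w$.

Suppose that $H_2(X,\mathbb{Z})$ is torsion free. Then $\alpha$ is determined by $(\beta,n)$, by the Atiyah-Hirzebruch spectral sequence, and $\Gamma$ is free. Multiplying orientations chosen on a basis of $\Gamma$ and on $v$, we can make all the signs trivial.

The virtual class $[P^t(w)]^{\vir}$ is that of Oh-Thomas~\cite{OT}, as extended to Deligne-Mumford stacks in \cite[App.~A]{Park}.

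\subsection{Virtual classes of smooth covers}
We need virtual classes on flag bundles and master spaces. The following is a variant of the construction in \cite[\S2]{BKLT}. We include the argument, because our spaces have finite stabilizers.

An \emph{affine model} of a separated Deligne-Mumford stack $Z$ is a composition of affine bundles $Y\to Z$, such that $Y$ is the quotient of an affine scheme by a torus. If $\Cs$ acts on $Z$, we require these data to be equivariant.

\begin{lem}\label{lem:model}
Let $U$ be a quasi-affine $\GL_d$-scheme. Consider the bundle of full flags over $[U/\GL_d]$, or the bundle $\mathbb{P}(\zz\oplus V_{\ell}/V_{\ell-1})$ over it. Every $\Cs$-invariant open substack which is separated and Deligne-Mumford has an affine model.
\end{lem}
\begin{proof}
The flag bundle is the quotient of $U$ by a Borel subgroup. Passing to a maximal torus is a composition of affine bundles. After this step, our substack is a torus quotient of a quasi-affine scheme $U'$. Embed $U'$ equivariantly as an open subset of an affine scheme, and cut out the complement by semi-invariants $f_1,\dots,f_k$. Then $\{\sum x_if_i=1\}\subset U'\times\mathbb{A}^k$ is affine, and it is an equivariant affine bundle over $U'$.
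\end{proof}

\begin{prop}\label{prop:vir}
Let $\xX$ be $\pP^t(w)$, $P^t(w)$, $\mM_{\alpha}$ or a product of such stacks, with tangent complex $\TT$. Let $f\colon Z\to\xX$ be smooth, and suppose that $Z$ has an affine model. Then there is a class $[Z]^{\vir}$ of dimension $\frac12\rk\TT+\dim f$ with the following properties.
\begin{enumerate}
\item It is compatible with products and with smooth pull-back. If $\xX$ is $P^t(w)$, or is an $\mM_{\alpha}$ without strictly semistable points, it is the pull-back of the virtual class of the moduli space of stable objects.
\item Suppose that $\Cs$ acts on $Z$ and that $f$ factors through $[Z/\Cs]$. Suppose that each fixed component $Z_j$ has a smooth morphism $f_j\colon Z_j\to\xX_j$ to a stack of the same kind, such that the fixed parts of $f^{\ast}\TT$ and $T_f$ are $f_j^{\ast}\TT_j$ and $T_{f_j}$, compatibly with the obstruction theories. Write the moving part of $f^{\ast}\TT$ as $\nN_j\oplus\nN_j^{\vee}[-2]$, with $\nN_j$ of positive weight. Then, for the induced orientations,
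\begin{align*}
[Z]^{\vir}=\sum_j\iota_{j\ast}\frac{[Z_j]^{\vir}}{e(\nN_j)\,e(T_f^{\mathrm{mov}})}.
\end{align*}
\end{enumerate}
\end{prop}
\begin{proof}
Let $a\colon Y\to Z$ be an affine model and put $g=fa$. Vector bundles on $Y$ are projective objects, also equivariantly. As in \cite[Prop.~4.1,~4.2]{OT}, we represent $g^{\ast}\TT$ by a self-dual complex of vector bundles
\begin{align*}
\mathsf{A}\to\mathsf{B}\to\mathsf{E}\to\mathsf{B}^{\vee}\to\mathsf{A}^{\vee}
\end{align*}
in degrees $[-1,3]$, where $\mathsf{E}$ is an oriented orthogonal bundle.

The cone of $\TT^{\vee}\to\mathbb{L}_{\xX}$ lies in degrees $\leqslant-2$. So the map $\Omega_g[-1]\to g^{\ast}\mathbb{L}_{\xX}$ lifts to $g^{\ast}\TT^{\vee}$, and the space of lifts is connected. Dually we get $\kappa\colon g^{\ast}\TT\to T_g[1]$, given by a map $\mathsf{A}\to T_g$. The fibre of $\kappa$ is dual to an obstruction theory on $Y$. Since $Y$ is Deligne-Mumford, $\mathsf{A}$ is a subbundle of $\mathsf{B}\oplus T_g$. Let $\mathsf{B}_Y$ be the quotient, and put
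\begin{align*}
\TT_Y=(\mathsf{B}_Y\to\mathsf{E}\to\mathsf{B}_Y^{\vee}).
\end{align*}
This is the symmetric reduction of $g^{\ast}\TT$ along $\kappa$, namely the cone of $\Omega_g[-3]\to\mathrm{fib}(\kappa)$. It does not depend on the choices, because $H^{>0}(T_g\otimes T_g)=0$. It has the same truncation $\tau_{\leqslant1}$ as $\mathrm{fib}(\kappa)$. So it gives a three term symmetric obstruction theory on $Y$. Let $C_Y\subset\mathsf{E}$ be its Behrend-Fantechi cone~\cite{BF}.

If $h\colon Y'\to Y$ is a smooth morphism of such quotients, then $\mathsf{B}_{Y'}$ is an extension of $h^{\ast}\mathsf{B}_Y$ by $T_h$, and $C_{Y'}=h^{\ast}C_Y$. So the isotropy of $C_Y$ can be tested on any smooth charts of $\xX$. It holds on the Darboux charts of \cite[Thm.~2.10]{BBBJ}, which are zero loci of isotropic sections. Thus $Y$ has an Oh-Thomas class, and this class commutes with $h^{\ast}$.

The map $a^{\ast}$ is an isomorphism of Chow groups, and we define $[Z]^{\vir}$ by $a^{\ast}[Z]^{\vir}=[Y]^{\vir}$. Taking fibre products of models shows that it is well defined and commutes with smooth pull-back. Oh-Thomas classes are compatible with products. For the last claim of (1), use a resolution pulled back from the moduli space, with $\oO[1]\oplus\oO[-3]$ added in the case of $\mM_{\alpha}$.

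For (2) we apply the localization theorem \cite[Thm.~7.1]{OT}, \cite[Prop.~A.5]{Park} to $Y$. It holds for separated Deligne-Mumford stacks whose fixed locus has the resolution property. It expresses $[Y]^{\vir}$ as the sum of the push-forwards of $[Y_j]^{\vir}\sqrt{e}(\mathsf{E}^{\mathrm{mov}})/e(\mathsf{B}_Y^{\mathrm{mov}})$, where $Y_j$ is the fixed locus over $Z_j$. Now $Y_j$ is an affine model of $Z_j$, and the fixed part of $\TT_Y$ is $\TT_{Y_j}$ by construction. Moreover
\begin{align*}
e(\mathsf{B}_Y^{\mathrm{mov}})/\sqrt{e}(\mathsf{E}^{\mathrm{mov}})=e(\nN_j)\,e(T_f^{\mathrm{mov}})\,e(T_a^{\mathrm{mov}}).
\end{align*}
The last factor is the Euler class of the normal bundle of $Y_j$ in $a^{-1}(Z_j)$. It cancels when we push forward to $a^{-1}(Z_j)$, and (2) follows.
\end{proof}

\section{A master space argument}
We fix $t_0$, $\sS$ and $V$ as before Lemma~\ref{lem:GIT}. In this section $\alpha$ has slope $t_0$, and $d_{\alpha}$ is the rank of $V$ on $\mM_{\alpha}$. We write $T_{\mathrm{fl}}$ for the relative tangent bundle of a bundle of full flags.

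Let $\widehat{M}_{\alpha}$ be the space of triples $(F,V_{\bullet},s)$. Here $F\in\mM_{\alpha}$, $V_{\bullet}$ is a full flag in $V(F[-1])$, and $s\in V_1$ is a vector which lies in $V(F'[-1])$ for no proper subsheaf $F'\in\sS$. The pairs $(F,s)$ form a GIT quotient of the total space of $V$, which is projective over the good moduli space of $\mM_{\alpha}$. The space $\widehat{M}_{\alpha}$ is a flag bundle over this quotient, so it is proper. We define
\begin{align*}
\eta_{\alpha}:=\frac{1}{d_{\alpha}!}\,(\widehat{M}_{\alpha}\to\mM_{\alpha})_{\ast}\big(e(T_{\mathrm{fl}})\cap[\widehat{M}_{\alpha}]^{\vir}\big)\in H_2(\mM_{\alpha}),
\end{align*}
where $T_{\mathrm{fl}}$ refers to the flags in $V(F[-1])$. If all sheaves in $\mM_{\alpha}$ are stable, then $\widehat{M}_{\alpha}$ is a bundle of flag varieties over their moduli space. In that case $\eta_{\alpha}$ maps to the virtual class, by Proposition~\ref{prop:vir}~(1).

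For $\eta\in H_2(\mM_{\alpha})$, we define $D_{\eta}\colon H^{\ast}(\underline{\aA}(w))\to H^{\ast}(\underline{\aA}(w-\alpha))$ by
\begin{align*}
D_{\eta}\phi:=\Res_z\int_{\eta}\frac{\phi(\II\oplus\FF\otimes\zz[-1])}{e(\RHom(\II,\FF)\otimes\zz)}.
\end{align*}

\begin{prop}\label{prop:onewall}
For $\phi\in H^{\ast}(\underline{\aA}(w))$, the expression $Q^w\int_{[P^{t_0+}(w)]^{\vir}}\phi$ equals
\begin{align*}
\sum_{\substack{k\geqslant0\\ w'+\alpha_1+\dots+\alpha_k=w}}Q^{w'}\prod_{i=1}^k\frac{d_{\alpha_i}\,Q^{\alpha_i}}{d_{\alpha_i}+\dots+d_{\alpha_k}}
\int_{[P^{t_0-}(w')]^{\vir}}D_{\eta_{\alpha_k}}\cdots D_{\eta_{\alpha_1}}\phi.
\end{align*}
\end{prop}
\begin{proof}
For $0\leqslant\ell\leqslant d$, call $(I,V_{\bullet})$ \emph{$\ell$-stable} if $\min J(F)>\ell$ for all $\sS$-subobjects and $\min J(F)\leqslant\ell$ for all $\sS$-quotients. Let $\widehat{P}_{\ell}(w)$ be the stack of these. For $\ell=0$ and $\ell=d$ we get the flag bundles over $P^{t_0+}(w)$ and $P^{t_0-}(w)$ respectively.

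\emph{Step 1: the master space.} Fix $\ell\geqslant1$. Choose integers
\begin{align*}
\theta_1>\dots>\theta_{\ell-1}\gg x_+\gg0>x_->\theta_{\ell+1}>\dots>\theta_d,
\end{align*}
and let $\theta_{\ell}=x$ vary in $[x_-,x_+]$. Then $\theta(J)>0$ if $\min J<\ell$, and $\theta(J)<0$ if $\min J>\ell$. If $\min J=\ell$, then $\theta(J)$ vanishes at one interior point of the interval. By Lemma~\ref{lem:GIT}, semistability for $x_-$ is $(\ell-1)$-stability, and semistability for $x_+$ is $\ell$-stability.

Put $\lL=V_{\ell}/V_{\ell-1}$. Consider the bundle of lines $\mathbb{P}(\zz\oplus\lL)$ over $\widehat{\pP}(w)$, with the polarization $\lL_{\theta}|_{x=x_-}\otimes\oO(x_+-x_-)$. Let $Z$ be its semistable locus, as in \cite{Tha}. It meets the section $\mathbb{P}(\zz)$ in $\widehat{P}_{\ell-1}(w)$, and the section $\mathbb{P}(\lL)$ in $\widehat{P}_{\ell}(w)$. Decomposing invariant sections into $\Cs$-weights, we see that any other point lies in $Z$ exactly when its image is semistable for some $x$.

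Let $(I,V_{\bullet})$ be semistable for $x$, and suppose that its stabilizer contains a one dimensional torus. Then it splits into weight spaces. Each summand of rank zero has $\theta(J)=0$, hence $\min J=\ell$. So there is just one such summand, and
\begin{align}\label{split}
(I,V_{\bullet})=(I',V'_{\bullet})\oplus(F[-1],V''_{\bullet}),\qquad\min J(F)=\ell.
\end{align}
Moreover $x$ is an interior point, and the torus acts non-trivially on $\lL$. It follows that no stabilizer of $Z$ contains a torus. Closed points have reductive stabilizers, so all points of $Z$ are GIT stable. The space $\overline{P}{}^{t_0}(w)$ is proper, by the proof of Theorem~\ref{thm:proper}. Hence $Z$ is a proper Deligne-Mumford stack. It has an affine model, by Lemma~\ref{lem:model}.

\emph{Step 2: localization.} The fixed locus of $\Cs$ on $Z$ consists of the two sections and of the points lying over the objects (\ref{split}). Take $x$ with $\theta(J(F))=0$. Then (\ref{split}) is semistable if and only if $(I',V'_{\bullet})$ is $(\ell-1)$-stable and $V''_1$ lies in $V(F'[-1])$ for no proper subsheaf $F'\in\sS$ of $F$. The point of $\mathbb{P}(\zz\oplus\lL)$ gives a basis of $V''_1$. So the remaining fixed components are
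\begin{align*}
\widehat{P}_{\ell-1}(w-\alpha)\times\widehat{M}_{\alpha},
\end{align*}
one for each $\alpha$ and each subset $J$ with $|J|=d_{\alpha}$ and $\min J=\ell$. On them, the universal complex is $\II'\oplus\FF\otimes\zz[-1]$.

By Lemma~\ref{lem:sum}, we can apply Proposition~\ref{prop:vir}~(2) to $f\colon Z\to\pP^{t_0}(w)$. We integrate $e(T_{\mathrm{fl}})\phi$. The result is a polynomial in $z$, so its residue is zero. The normal bundles of $\widehat{P}_{\ell-1}(w)$ and $\widehat{P}_{\ell}(w)$ have Euler classes $c_1(\lL)-z$ and $z-c_1(\lL)$. On the other components $T_f^{\mathrm{mov}}=T_{\mathrm{fl}}^{\mathrm{mov}}$, and its Euler class cancels against the insertion. Writing $\langle\phi\rangle_{w,\ell}=Q^w\int_{[\widehat{P}_{\ell}(w)]^{\vir}}e(T_{\mathrm{fl}})\phi$, we obtain
\begin{align}\label{recursion}
\langle\phi\rangle_{w,\ell-1}=\langle\phi\rangle_{w,\ell}+\sum_{\alpha}\sum_{\substack{|J|=d_{\alpha}\\ \min J=\ell}}d_{\alpha}!\,\langle D_{\eta_{\alpha}}\phi\rangle_{w-\alpha,\ell-1}\,Q^{\alpha}.
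\end{align}

\emph{Step 3: iteration.} Start from $\langle\phi\rangle_{w,0}=d!\,Q^w\int_{[P^{t_0+}(w)]^{\vir}}\phi$, and apply (\ref{recursion}) until the index $\ell$ is maximal in every term. We get one term for each sequence $\alpha_1,\dots,\alpha_k$ and each choice of disjoint subsets $J_i\subset\{1,\dots,d\}$ with $|J_i|=d_{\alpha_i}$ and $\min J_1<\dots<\min J_k$. Put $d'=d-\sum d_{\alpha_i}$. The number of such choices is
\begin{align*}
\frac{d!}{d'!\prod_id_{\alpha_i}!}\prod_{i=1}^k\frac{d_{\alpha_i}}{d_{\alpha_i}+\dots+d_{\alpha_k}}.
\end{align*}
The flag bundle over $P^{t_0-}(w')$ contributes a factor $d'!$. Dividing by $d!$ gives the formula.
\end{proof}

\section{Proof of the wall-crossing formula}\label{sec:sum}

\subsection{Curves interact in pairs}
For $\eta\in H_2(\mM_{\alpha})$ and $\eta'\in H_2(\mM_{\alpha'})$, put $S(\eta)=\int_{\eta}\ch_3(\FF)$. Define $A(\eta)$ and $B(\eta,\eta')$ by (\ref{def:AB}), with $\eta,\eta'$ in place of $\sM_{\alpha},\sM_{\alpha'}$. A \emph{matching} of $\{1,\dots,k\}$ is a collection of disjoint two element subsets.

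\begin{lem}\label{lem:wick}
For $\eta_i\in H_2(\mM_{\alpha_i})$ we have
\begin{align*}
D_{\eta_k}\cdots D_{\eta_1}\Phi=\Phi\cdot\sum_{\mathrm{matchings}}\ \prod_{\substack{i<j\\ \mathrm{matched}}}B(\eta_i,\eta_j)\prod_{i\ \mathrm{unmatched}}A(\eta_i).
\end{align*}
\end{lem}
\begin{proof}
The class $\Phi$ takes direct sums to products. So the left hand side is
\begin{align}\label{iterated}
\Phi\cdot\Res_{z_k}\cdots\Res_{z_1}\int_{\eta_1\times\dots\times\eta_k}\prod_i\Psi_{\alpha_i}(z_i)\prod_{i<j}e\big(\RHom(\FF_j,\FF_i)\otimes\zz_i\zz_j^{-1}\big),
\end{align}
expanded in powers of $z_j/z_i$ for $i<j$. By linearity, we may assume that $\eta_i$ is the class of a connected closed oriented real surface $\Sigma_i$. Let $\xi_i\in H^2(\Sigma_i)$ be its point class.

The support of $\FF_i$ has fibrewise codimension at least three, so $\ch_m(\FF_i)=0$ for $m<3$. Hence every K\"unneth component of $\ch(\FF_i)$ on $X\times\Sigma_i$ has degree at least $4$ along $X$. The only one of degree $4$ is $S(\eta_i)\otimes\xi_i$. As $X$ has real dimension $8$, the Grothendieck-Riemann-Roch theorem gives
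\begin{align*}
\ch(\RHom(\FF_j,\FF_i))=-(S(\eta_i)\cdot S(\eta_j))\,\xi_i\xi_j.
\end{align*}
Therefore the factor of the pair $i<j$ in (\ref{iterated}) is
\begin{align*}
1+\frac{(S(\eta_i)\cdot S(\eta_j))\,\xi_i\xi_j}{(z_i-z_j)^2}
=1+(S(\eta_i)\cdot S(\eta_j))\,\xi_i\xi_j\sum_{m\geqslant1}m\,z_i^{-m-1}z_j^{m-1}.
\end{align*}
Since $\xi_i^2=0$, the product of these factors is a sum over matchings. Finally $\int_{\Sigma_i}\xi_i\Psi_{\alpha_i}=\psi_{\alpha_i}$, and taking residues gives the lemma.
\end{proof}

\subsection{Summation over the walls}
Fix $w$ and generic $t<t'$ with $t\neq-\infty$. Take a real number $a<t$, and choose one functor $V$ for $\bB(w,a)$. Put
\begin{align*}
p_{\alpha,\alpha'}=\begin{cases}1,&\mu(\alpha)>\mu(\alpha'),\\ d_{\alpha}/(d_{\alpha}+d_{\alpha'}),&\mu(\alpha)=\mu(\alpha'),\\ 0,&\mu(\alpha)<\mu(\alpha').\end{cases}
\end{align*}

\begin{prop}\label{prop:exp}
The coefficients of $Q^w$ in $\PT^{t'}_v(\Phi)$ and in
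\begin{align}\label{expV}
\PT^t_v\bigg(\Phi\cdot\exp\Big(\sum_{\alpha}A(\eta_{\alpha})Q^{\alpha}+\sum_{\alpha,\alpha'}p_{\alpha,\alpha'}B(\eta_{\alpha},\eta_{\alpha'})Q^{\alpha}Q^{\alpha'}\Big)\bigg)
\end{align}
agree. The sums run over classes with slope between $t$ and $t'$.
\end{prop}
\begin{proof}
Only classes of objects in $\bB(w,a)$ contribute, so all sums are finite. Apply Proposition~\ref{prop:onewall} at each of the finitely many slopes which occur, in decreasing order. This gives a sum over the sequences $(\alpha_1,\dots,\alpha_k)$ with non-increasing slopes. Its terms are weighted integrals of $D_{\eta_{\alpha_k}}\cdots D_{\eta_{\alpha_1}}\Phi$ over the $P^t(w')$.

The weights are probabilities. Given any sequence of classes, attach to the indices independent exponential random variables with rates $d_{\alpha_i}$. Order the indices by decreasing slope, and break ties by increasing value of these variables. Exponential variables with rates $d_1,\dots,d_m$ are increasing with probability $\prod_id_i/(d_i+\dots+d_m)$. So the weight of a sequence is the probability that the random order is $1,\dots,k$.

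We may therefore sum over all sequences with weight $1/k!$, and take the expected value of the product of the operators in the random order. By Lemma~\ref{lem:wick}, the term of a matching depends only on the order within each matched pair. For disjoint pairs these orders are independent, and $i$ precedes $j$ with probability $p_{\alpha_i,\alpha_j}$. So in the expected value, a pair contributes
\begin{align*}
p_{\alpha_i,\alpha_j}B(\eta_{\alpha_i},\eta_{\alpha_j})+p_{\alpha_j,\alpha_i}B(\eta_{\alpha_j},\eta_{\alpha_i}).
\end{align*}
The exponential formula, for partitions of a set into blocks of size one and two, now gives (\ref{expV}).
\end{proof}

\subsection{The classes $\sM_{\alpha}$}\label{sec:classes}
It remains to remove the dependence on $V$. Let $\alpha_1,\alpha_2$ have the same slope, and choose $F_i\in\mM_{\alpha_i}$. Let $\vartheta_{\alpha_1,\alpha_2}\in H_2(\mM_{\alpha_1+\alpha_2})$ be the class of the family $F_1\boxtimes\oO(1)\oplus F_2\boxtimes\oO$ over $\mathbb{P}^1$. Then
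\begin{align*}
S(\vartheta_{\alpha_1,\alpha_2})=0,\qquad
A(\vartheta_{\alpha_1,\alpha_2})=\Res_z(\psi'_{\alpha_1}\psi_{\alpha_2})=\sum_{j\in\mathbb{Z}}j\,\psi_{\alpha_1,j}\,\psi_{\alpha_2,-j}.
\end{align*}
We define $\sM_{\alpha}$ by
\begin{align}\label{def:M}
\sM_{\alpha}Q^{\alpha}=\eta_{\alpha}Q^{\alpha}+\sum_{\substack{\alpha_1+\alpha_2=\alpha\\ \mu(\alpha_1)=\mu(\alpha_2)}}\frac{d_{\alpha_1}-d_{\alpha_2}}{4d_{\alpha}}\,\big(S(\eta_{\alpha_1})\cdot S(\eta_{\alpha_2})\big)\,\vartheta_{\alpha_1,\alpha_2}\,Q^{\alpha_1}Q^{\alpha_2}.
\end{align}
If there are no strictly semistable sheaves, the sum is empty. In general $S_{\alpha}=S(\eta_{\alpha})$, and
\begin{align*}
(S_{\alpha_1}\cdot S_{\alpha_2})\,A(\vartheta_{\alpha_1,\alpha_2})=B_{\alpha_1,\alpha_2}-B_{\alpha_2,\alpha_1}.
\end{align*}
For equal slopes, $p_{\alpha_1,\alpha_2}-\frac12=(d_{\alpha_1}-d_{\alpha_2})/(2d_{\alpha_1+\alpha_2})$. Hence the exponent in (\ref{expV}) is equal to the exponent in Theorem~\ref{intro:wcf}.

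\begin{lem}\label{lem:indep}
The classes $S_{\alpha}$ and $A_{\alpha}$ do not depend on $V$, or on the sheaves chosen in (\ref{def:M}).
\end{lem}
\begin{proof}
Let $\sS$ be the category of semistable sheaves of slope $\mu(\alpha)$. A sheaf in $\mM_{\alpha}$ has subobjects in $\sS$ of only finitely many classes $\alpha'$. By induction, we may assume the lemma for those with $\alpha'\neq\alpha$. Take $m\gg0$ and put $H=\pi_{\ast}\FF(m)$.

The stack of pairs $s\colon\oO_X(-m)\to F$ with $F\in\mM_{\alpha'}$ is the total space of the vector bundle $H$. It has the same good moduli space as $\mM_{\alpha'}$. The proofs of Lemma~\ref{lem:GIT} and Proposition~\ref{prop:onewall} apply to these stacks in place of the $\pP^{t_0}(w)$, as follows. The $\sS$-subobjects are the subsheaves of $F$ in $\sS$. The $\sS$-quotients are the quotients in $\sS$ which kill $s$. Virtual classes are taken relative to $\mM_{\alpha'}$. On a fixed component of sums $(F',s)\oplus F$, the denominator is the Euler class of
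\begin{align*}
\big(H+\RHom(\FF'[-1],\FF)\big)\otimes\zz=\RHom(\II',\FF)\otimes\zz,\qquad\II'=(\oO_X(-m)\to\FF').
\end{align*}

Below the wall, only the pair with $F=0$ is stable. Above the wall we get the projective schemes of Joyce-Song pairs, whose virtual classes do not involve $V$. By the argument of Proposition~\ref{prop:exp}, their generating series is the exponential in Theorem~\ref{intro:wcf} for this one slope, evaluated at $\II=\oO_X(-m)$.

Let $\Delta$ be the difference between two versions of $\sM_{\alpha}$. Comparing the coefficients of $Q^{\alpha}$, we find
\begin{align*}
\Res_z\int_{\Delta}\frac{\phi(\FF\otimes\zz)}{e(H\otimes\zz)}=0
\end{align*}
for every polynomial $\phi$ in descendents. If $\lambda$ is such a polynomial of cohomological degree two, then $\lambda(\FF\otimes\zz)=\lambda(\FF)+\mathrm{wt}(\lambda)z$ for a number $\mathrm{wt}(\lambda)$. Suppose that $\mathrm{wt}(\lambda)=0$, and take $\phi=\lambda\,c_{h-1}(H)$ with $h=\rk H$. The equation becomes $h\int_{\Delta}\lambda=0$.

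So there is a constant $c$ with $\int_{\Delta}\lambda=c\cdot\mathrm{wt}(\lambda)$ for all $\lambda$. In other words, on descendents $\Delta$ acts as $c$ times the family $F\boxtimes\oO(1)$ over $\mathbb{P}^1$. Therefore $S(\Delta)=0$, and for any $\II$ we have $A(\Delta)=c\Res_z\psi'_{\alpha}=0$.
\end{proof}

We may thus fix $\sM_{\alpha}$ once and for all, using any $V$ adapted to the sheaves in $\mM_{\alpha}$ and their subobjects of the same slope.

\begin{proof}[Proof of Theorem \ref{intro:wcf}]
For $t\neq-\infty$, the theorem follows from Proposition~\ref{prop:exp}, the computation after (\ref{def:M}), and Lemma~\ref{lem:indep}.

Let $t=-\infty$ and fix $w$. A class $w'$ can contribute to the coefficient of $Q^w$ only if $\omega\ch_3(w')\geqslant\omega\ch_3(w)$ and $\vd(w')\geqslant0$. By Lemma~\ref{lem:bdd}~(2), only finitely many such $w'$ have a stable object for some negative parameter. By Corollary~\ref{cor:walls}, there is an irrational $a<\min(0,t')$ such that $P^a(w')=P^{-\infty}(w')$ and $\vd(w')<-a$ for all of them.

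The numerator of (\ref{def:Psi}) has no negative powers of $z$. So $A_{\alpha}$ and $B_{\alpha',\alpha}$ have cohomological degree at least $-2\chi_v(\alpha)$. If $\mu(\alpha)<a$, this exceeds $2\vd(w')$. Hence every term containing a slope less than $a$ integrates to zero, and the formula for $-\infty$ reduces to the formula for $a$.
\end{proof}

\section{GV type formula and surface counting}

\subsection{Primary insertions}
Take $\Phi=e^{\tau(\gamma)+\rho(\delta)}$. Then $\Phi(\FF\otimes\zz[-1])=e^{\tau(\gamma)}$ does not depend on $z$, where now $\tau(\gamma)=\pi_{\ast}(\gamma\cup\ch_3(\FF))$. Put $\nN=\RHom(\II,\FF)$, and let $\nN_{\alpha}$ be its restriction to a point of $\mM_{\alpha}$. With $\chi=\chi_v(\alpha)$ and $\chi'=\chi_v(\alpha')$, the definitions (\ref{def:AB}) become
\begin{align}\label{primaryAB}
A_{\alpha}=\int_{\sM_{\alpha}}e^{\tau(\gamma)}c_{1-\chi}(-\nN),\qquad
B_{\alpha,\alpha'}=(S_{\alpha}\cdot S_{\alpha'})\sum_{j=1}^{-\chi}j\,c_{-\chi-j}(-\nN_{\alpha})\,c_{j-\chi'}(-\nN_{\alpha'}).
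\end{align}
In rank one, Theorem~\ref{intro:wcf} with these terms is the primary $\PT_0/\PT_1$ correspondence.

\begin{proof}[Proof of Theorem \ref{intro:GV}]
We apply Theorem~\ref{intro:wcf} between $0-$ and $t$. All classes have $\chi\geqslant0$, so $B_{\alpha,\alpha'}=0$ by (\ref{primaryAB}). Moreover $A_{\alpha}=0$ for $\chi>1$, and $A_{\alpha}=N_{\alpha}(\gamma)$ for $\chi=1$.

Let $\chi=0$. Since $\det\II\cong L$, the class $e^{-b}\ch(\II)$ has no term of cohomological degree two. So the Grothendieck-Riemann-Roch theorem gives
\begin{align*}
c_1(\nN)=r\,\pi_{\ast}\big[e^{-b}\ch(\FF)\td_X\big]_5+\pi_{\ast}\Big(\big(\ch_2(\II)-\tfrac{c_1(v)^2}{2r}\big)\ch_3(\FF)\Big),
\end{align*}
where $[-]_5$ is the part of complex degree five. The second term has the K\"unneth component $-\tau(\sigma)$ in $H^2(\mM_{\alpha})$, and the component $-\rho(\beta_{\alpha})$ in $H^2(P^{0-}(w))$. Its component in $H^1\otimes H^1$ does not contribute to the integral over $\sM_{\alpha}$. Hence
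\begin{align*}
A_{\alpha}=re_{\alpha}+N_{\alpha}(\sigma)+N_{\alpha}(\gamma)\,\rho(\beta_{\alpha}).
\end{align*}
The last term replaces $\delta$ by $\delta'$.
\end{proof}

\subsection{Surface counting}
From now on we assume that $H_2(X,\mathbb{Z})$ is torsion free, and we choose orientations with trivial signs. We write $\alpha=(\beta,n)$ and $Q^{\alpha}=y^nq^{\beta}$.

First let $v=[\oO_X]$ and $L=\oO_X$. A $Z_{0-}$-stable pair with $G\neq0$ has virtual dimension $\chi(G)<0$. So $\PT_v^{0-}=Q^v$, if the point $\oO_X$ is oriented positively. Theorem~\ref{intro:GV} then gives, for generic $t>0$,
\begin{align}\label{curves}
\PT^t(X)(\exp(\gamma))=\prod_{\omega\cdot\beta>1/t}\exp(yq^{\beta})^{N_{(\beta,1)}(\gamma)}\cdot\prod_{\beta}\exp(q^{\beta})^{e_{(\beta,0)}}.
\end{align}
The classes $\sM_{\alpha}$ are the same for all $v$ with $c_1(v)=0$. Substituting (\ref{curves}) into Theorem~\ref{intro:GV}, we obtain the following factorization.

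\begin{cor}\label{cor:surface}
Let $r=1$ and $L=\oO_X$, so that $\sigma$ is the class of the surface. For every generic $t>0$,
\begin{align*}
\PT^t_v(\gamma,\delta)=\PT^t(X)(\exp(\gamma))\cdot\prod_{\beta}\exp(q^{\beta})^{N_{(\beta,0)}(\sigma)}\cdot\PT_v^{0-}\Big(\gamma,\ \delta+\sum_{\beta}N_{(\beta,0)}(\gamma)\,\beta\,q^{\beta}\Big).
\end{align*}
\end{cor}

\begin{rmk}\label{rmk:KT}
Karpov-Thimm \cite{KT} prove, for the orientation of \cite{Kar}, that
\begin{align*}
\sum_{\beta}P_{0,\beta}q^{\beta}=\prod_{\beta}M(q^{\beta})^{n_{1,\beta}},\qquad
\frac{\sum_{\beta}P_{1,\beta}(\gamma)q^{\beta}}{\sum_{\beta}P_{0,\beta}q^{\beta}}=\sum_{\beta}n_{0,\beta}(\gamma)q^{\beta},
\end{align*}
where $M$ is the MacMahon function. Suppose that our orientations agree with that one on the spaces of PT pairs with $n=0,1$. Then (\ref{curves}) gives $N_{(\beta,1)}=n_{0,\beta}$. For $c_1(v)=0$, it also shows that the $e_{\alpha}$ contribute $\prod_{\beta}M(q^{\beta})^{rn_{1,\beta}}$ to Theorem~\ref{intro:GV}. We have not computed the signs $\epsilon$ for the orientation of \cite{Kar}, and nothing else in this paper depends on this comparison.
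\end{rmk}

\subsection{Tautological insertions}
We end with the wall $t_0=\infty$. Let $r=1$ and $L=\oO_X$, and let $\oO\to\mathbb{G}$ be the universal pair. For a line bundle $H$ on $X$, consider the Chern polynomial
\begin{align*}
\Phi_H=\sum_iu^ic_i\big(\mathbf{R}\pi_{\ast}(\mathbb{G}\otimes H)\big)=\sum_iu^ic_i\big(-\mathbf{R}\pi_{\ast}(\II\otimes H)\big).
\end{align*}
For curves, the next formula was conjectured by Cao-Kool-Monavari~\cite{CKM}, and special cases were proved by Park~\cite{Park}. For surfaces, it is a cohomological version of the correspondence proposed in \cite{BKP2}.

\begin{cor}\label{cor:taut}
We have
\begin{align*}
\PT^{\infty+}_v(\Phi_H)=\PT_v^{\infty-}(\Phi_H)\cdot\sum_{n\geqslant0}y^n\int_{[\mathrm{Hilb}^n(X)]^{\vir}}\Phi_H.
\end{align*}
\end{cor}
\begin{proof}
The logarithm of $\Phi_H$ is linear in descendents, so Theorem~\ref{intro:wcf} applies. Only the classes $\alpha=(0,n)$ occur, and they have $S_{\alpha}=0$. The numerator of $\Psi_{\alpha}$ is a polynomial of degree $n$ in $z$ with leading coefficient $u^n$, and $\nN$ has rank $n$. So
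\begin{align*}
A_{\alpha}=u^n\int_{\sM_{\alpha}}\big(c_1(\pi_{\ast}(\FF\otimes H))-c_1(\nN)\big).
\end{align*}
Since $\ch_1(\II)=0$, we have $c_1(\nN)=c_1(\pi_{\ast}\FF)$. Thus the two series differ by a scalar series in $y$ and $u$, which is independent of $v$. We identify it by taking $v=[\oO_X]$ and $\beta=0$.
\end{proof}

\end{document}
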